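\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\len}{len}
\def\phi{\varphi}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Perron-Frobenius for free group endomorphisms]{Perron-Frobenius theory and frequency convergence for free group endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Perron-Frobenius convergence theorem for the action of an arbitrary endomorphism of a finitely generated free group on invariant measures (currents). After passing to a power, every orbit that does not reach zero converges, up to normalization, to an eigenvector. The power is bounded in terms of the rank.

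It follows that all factor frequencies converge along the iterates of any word. Frequency convergence for reducible substitutions is the special case in which no cancellation occurs.
\end{abstract}

\maketitle

\section{Introduction}

A substitution acts on letter counts through its incidence matrix, so that its asymptotics are governed by Perron-Frobenius theory. Lustig and Uyanik \cite{LU1} carried this principle from the primitive to the reducible case. They proved that, under a suitable power of an expanding non-negative integer matrix, the normalized iterates of every non-zero non-negative vector converge to an eigenvector. They deduced that, for a suitable power $\zeta$ of an expanding substitution, the frequency of every factor in $\zeta^t(a)$ converges.

A substitution is an endomorphism of a free group whose iteration involves no cancellation. Once cancellation is allowed, letter counts no longer transform linearly. There is still a positive linear operator, but it acts on an infinite dimensional cone. The purpose of this paper is to prove the convergence theorem for this operator, with no hypothesis on the endomorphism or on the initial vector.

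\smallskip

Let $F$ be the free group on an alphabet $A$ with $N\ge1$ letters. By a \emph{current} we mean a finite shift-invariant measure on the space of biinfinite reduced words in $A^{\pm1}$. Examples are the invariant measures on $A^\Z$, and the \emph{geodesic currents}, which are the currents invariant under inversion of words. Every endomorphism of $F$ acts on currents (see \S\ref{currents}), and we write $\phi^t\mu$ for the image of $\mu$ under $\phi^t$. Currents carry the weak-$*$ topology.

\begin{thm}\label{main}
For every endomorphism $\phi$ of $F$ there are an integer $p\geq1$ and a finite set of pairs $(\lambda,d)\in\R_{>0}\times\Z_{\ge0}$ with the following property. For every current $\mu$, either $\phi^t\mu=0$ for all $t\ge N$, or for one of these pairs the limit
\[
\mu_\infty=\lim_{t\to\infty}\frac{\phi^{pt}\mu}{t^d\lambda^{pt}}
\]
exists, is non-zero, and satisfies $\phi^p\mu_\infty=\lambda^p\mu_\infty$.

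The integer $p$ can be taken to be the order of a permutation of $38N$ letters.
\end{thm}

Thus $\operatorname{lcm}(1,\dots,38N)$ works for all $\phi$, and by Landau's theorem each single $\phi$ admits a $p$ with $\log p=O(\sqrt{N\log 2N})$. Only the constant $38$ can be improved, since an automorphism that permutes $A$ forces $p$ to be a multiple of its order (Remark \ref{sharp}).

Write $|g|$ for the length of the reduced word $g$, and $|g|_w$ for the number of occurrences of $w$ in it. In \S\ref{words} we deduce:

\begin{thm}\label{freq}
For every endomorphism $\phi$ of $F$ there is $p\ge1$ such that the following holds for every $g\in F$. Either $\phi^{pt}(g)$ is eventually constant, or $|\phi^{pt}(g)|\sim c\,t^d\lambda^{pt}\to\infty$ for some $c,d,\lambda$, and the limit frequency
\[
\lim_{t\to\infty}\frac{|\phi^{pt}(g)|_w}{|\phi^{pt}(g)|}
\]
exists for every non-empty reduced word $w$.
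\end{thm}

On a finite index subgroup of $\operatorname{Aut}(F)$ no power is needed for geodesic currents:

\begin{thm}\label{IA}
Let $\phi$ be an automorphism that acts trivially on $H_1(F;\Z/3)$. Then Theorem \ref{main} holds with $p=2$, and for geodesic currents it holds with $p=1$. In particular every $\phi$-orbit of projectivized geodesic currents converges to a fixed point.
\end{thm}

The closest earlier results are North-South theorems for special classes of automorphisms. They are due to Martin \cite{Ma} and Uyanik \cite{Uy} for fully irreducible automorphisms, and to Lustig and Uyanik \cite{LU2} for hyperbolic ones; see also Clay and Uyanik \cite{CU}. Gupta \cite{Gup} and Guerch \cite{Gue} proved versions for relative currents. Guerch treats all exponentially growing automorphisms, in a space from which the polynomially growing part has been removed. These theorems give uniform attraction to a limit set, which in the reducible case is a simplex. Theorem \ref{main} instead gives convergence of each individual orbit, and it includes polynomially growing automorphisms, non-surjective endomorphisms, and currents that grow slowly or decay. It is the analogue for currents of the theorem of Levitt and Lustig \cite{LL} that automorphisms have asymptotically periodic dynamics on $F\cup\partial F$. For automorphisms, growth of the form $t^d\lambda^t$ for conjugacy classes is due to Levitt \cite{Le}.

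\smallskip

The proof of Theorem \ref{main} occupies \S\S\ref{growth}--\ref{periods}. Section \ref{growth} is elementary and treats recursions without cancellation. In \S\ref{auto} we prove convergence for automorphisms. The use of completely split train tracks to reduce the iteration of one path to a substitution is familiar from \cite{LU2,Gup,Gue}. A general current, however, may never become completely split. The main new step is Proposition \ref{dichotomy}, proved in \S\ref{proofdich}: an ergodic current either eventually splits into a stationary sequence of loops, or loses its weight on its top stratum. In the second case it turns out to be an eigenvector already. In \S\ref{endo} we pass to endomorphisms by means of a structure theorem of Mutanguha \cite{Mu}, and in \S\ref{periods} we bound the power.

\section{Currents and graph maps}\label{currents}

Graphs are finite and connected. Paths are reduced, and they are finite edge paths unless stated otherwise. A \emph{graph map} $h$ sends vertices to vertices and edges to possibly trivial paths, and $h_\#u$ denotes the reduction of $h(u)$.

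A \emph{line} in a graph $G$ is a biinfinite path $\ell=\dots e_0e_1e_2\dots$, and a \emph{current} on $G$ is a finite shift-invariant Borel measure $\mu$ on the space of lines. For a non-trivial path $w$ let $\mu(w)$ be the measure of the cylinder $\{e_1\cdots e_{|w|}=w\}$. The total mass is $\|\mu\|=\sum_e\mu(e)$, summed over oriented edges. Currents converge if and only if all their weights $\mu(w)$ do. A circuit $c$ defines the \emph{counting current} $\eta_c$, for which $\eta_c(w)$ is the number of occurrences of $w$ in the cyclic word $c$.

For a graph map $h:G\to G'$ set
\begin{equation}\label{action}
(h\mu)(w)=\lim_{n\to\infty}\frac1n\int|h_\#(e_1\cdots e_n)|_w\,d\mu .
\end{equation}
The reduction of a product $uv$ is a prefix of $u$ followed by a suffix of $v$. Hence the integrand is subadditive up to the constant $|w|$, and the limit exists. If $\mu$ is ergodic of mass $1$, then by Kingman's theorem the formula holds almost surely without the integral. The numbers (\ref{action}) satisfy the Kirchhoff conditions $\nu(w)=\sum_e\nu(we)=\sum_e\nu(ew)$, so they define a current. The map $\mu\mapsto h\mu$ is linear, commutes with integration, depends only on the homotopy class of $h$, and sends $\eta_c$ to $\eta_{h_\#c}$. Taking for $G=G'$ the rose with petals $A$, we obtain the action used in Theorem \ref{main}.

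\begin{lem}\label{cont}
Let $h$ be a $\pi_1$-injective graph map.

(a) If $\nu$ is a current and $u_n$ are random paths with $\frac1n\E|u_n|_v\to\nu(v)$ for all $v$, then $\frac1n\E|h_\#u_n|_w\to(h\nu)(w)$ for all $w$.

(b) The map $\mu\mapsto h\mu$ is continuous, and $(h\circ k)\mu=h(k\mu)$ for every graph map $k$.

The identity in (b) also holds for arbitrary $h$ if $k$ is an immersion that sends edges to edges.
\end{lem}

\begin{proof}
Put $Q(u)=|h_\#u|_w$. By bounded cancellation \cite{Co,Mu} there is $C$ with $|Q(uv)-Q(u)-Q(v)|\le C$ whenever $uv$ is reduced. Cut $u$ into blocks of length $m$ in each of the $m$ possible phases, and average. This gives
\[
\Big|Q(u)-\frac1m\sum_{|v|=m}|u|_v\,Q(v)\Big|\le \frac{C|u|}m+C_m
\]
with $C_m$ independent of $u$. Taking $u=e_1\cdots e_n$, we see that $\frac1m\sum_{|v|=m}\nu(v)Q(v)$ is within $C\|\nu\|/m$ of $(h\nu)(w)$. This proves continuity. Taking $u=u_n$, and letting first $n$ and then $m$ tend to infinity, proves (a). The identity in (b) is the case $u_n=k_\#(e_1\cdots e_n)$ of (a). The last assertion is immediate from (\ref{action}).
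\end{proof}

Currents are the same as $\pi_1G$-invariant Radon measures on the ordered pairs of distinct ends of the universal cover. For $\pi_1$-injective $h$, formula (\ref{action}) is the usual push-forward (see \cite{Ka}). In particular, if $\mu$ is concentrated on an invariant set $X$ of lines, then $h\mu$ is concentrated on the lines $h_\#\ell$ with $\ell\in X$. Homotopy equivalences identify the currents on different graphs and preserve ergodicity. We may therefore represent $\phi$ on any convenient graph.

\section{Dynamics of words and substitutions}\label{words}

\begin{proof}[Proof of Theorem \ref{freq}, assuming Theorem \ref{main}]
Extend $\phi$ to $F*\langle s\rangle$ by $\phi(s)=s$, and apply Theorem \ref{main} to $\mu=\eta_{gs}$. The current $\phi^t\mu=\eta_{\phi^t(g)s}$ has mass $|\phi^t(g)|+1$, and its weight on a word $w\in F$ is $|\phi^t(g)|_w$. If $t^d\lambda^{pt}$ is unbounded, the second alternative of Theorem \ref{freq} follows. Otherwise $(\lambda,d)=(1,0)$. Then the words $\phi^{pt}(g)$ have bounded length, and for each $u\in F$ the integers $(\phi^{pt}\mu)(sus)$ converge. These integers record whether $\phi^{pt}(g)=u$, so $\phi^{pt}(g)$ is eventually constant.
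\end{proof}

\begin{rem}
Theorem \ref{freq} contains \cite[Theorem 1.2]{LU1}, and it allows erasing and non-growing letters. If $\zeta$ has incidence matrix $M$ and $\mu=\sum v_i\eta_{a_i}$, then the letter weights of $\zeta^t\mu$ form the vector $M^t\vec v$. So Theorem \ref{main} also contains the matrix theorem \cite[Theorem 1.1]{LU1}, up to passing to a power. It shows further that \emph{every} invariant measure on $A^\Z$ that is not erased converges projectively under a power of $\zeta$.

For substitutions there is a large related literature. Lengths and letter counts for arbitrary morphisms are treated in \cite{CLR}, logarithmic frequencies in \cite{Be}, and the invariant measures on reducible substitution subshifts in \cite{BKMS,BHL}.
\end{rem}

\begin{rem}\label{sharp}
(1) If $\phi$ permutes $A=\{a_1,\dots,a_N\}$ and $\mu=\sum i\,\eta_{a_i}$, then $\phi^{pt}\mu$ converges projectively only if $\phi^p$ is the identity.

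(2) Values $\lambda<1$ occur. For instance, the invariant measure on the subshift of the Fibonacci substitution $\zeta$ is contracted by the automorphism $\zeta^{-1}$. For automorphisms a non-zero counting current never decays, so Theorem \ref{main} is not a formal consequence of Theorem \ref{freq}.
\end{rem}

\section{Growth types and recursions}\label{growth}

\subsection{Regular sequences}
A \emph{growth type} is a function $\gamma(t)=t^d\lambda^t$ with $\lambda>0$ and $d\in\Z_{\geq 0}$. Growth types are totally ordered by asymptotic size. A sequence $a_t$ of non-negative numbers, or of currents, \emph{has type} $\gamma$ if $a_t/\gamma(t)$ converges to a non-zero limit. It is \emph{regular} if it has a type or is eventually zero. Finite sums of regular sequences are regular, and the largest type prevails.

A numerical sequence $b$ is \emph{subordinate} to a regular sequence $a$ if $0\le b_t\le a_t$ and, in case $a$ has type $\gamma$, the ratio $b_t/\gamma(t)$ converges. We write $(a*b)_t=\sum_{s\le t}a_{t-s}b_s$.

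As in \cite{LU1}, a non-negative matrix is in \emph{primitive Frobenius form} if, after reordering the coordinates, it is block triangular with primitive or zero diagonal blocks. The power $M^p$ has this form whenever $p$ is a multiple of the periods of the irreducible blocks of $M$. Part (b) below is known \cite{FS,Ro,LU1}.

\begin{lem}\label{conv}
(a) If $a$ and $a'$ are regular, so is $a*a'$. If moreover $b$ is subordinate to $a'$, then $a*b$ is subordinate to $a*a'$.

(b) If $M$ is in primitive Frobenius form, then every entry of $M^t$ is a regular sequence.
\end{lem}

\begin{proof}
(a) Let $a_t/(t^d\lambda^t)\to\alpha$ and $b_t/(t^{d'}\lambda'^t)\to\beta$. If $\lambda>\lambda'$, or if $b$ is eventually zero, dominated convergence gives $(a*b)_t/(t^d\lambda^t)\to\alpha\sum_sb_s\lambda^{-s}$. The case where $\lambda<\lambda'$, or $a$ is eventually zero, is symmetric. If $\lambda=\lambda'$, Riemann sums give
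\[
\frac{(a*b)_t}{t^{d+d'+1}\lambda^t}\longrightarrow\alpha\beta\int_0^1x^d(1-x)^{d'}dx .
\]
Apply this to $b$ and to $a'$.

(b) An entry of $M^t$ is a weighted count of walks. Sort the walks according to their steps between different blocks. The entry becomes a finite non-negative combination of shifted convolutions of entries of powers of diagonal blocks. The latter are regular by the Perron-Frobenius theorem.
\end{proof}

\subsection{Tame sequences of paths}

\begin{defn}
A sequence of paths $u_t$ is \emph{tame} if it is eventually constant, or if all of the following hold: the lengths $|u_t|$ have an unbounded type; each sequence $|u_t|_w$ is subordinate to $|u_t|$; and for each $n$ the prefix and the suffix of length $n$ of $u_t$ are eventually constant.
\end{defn}

\begin{lem}\label{rec}
Consider finitely many sequences of paths $u^i$ (``variables'') and $v^k$ (``inputs''). Suppose that for each $i$ there is a word $W_i$ in the symbols $u^j,v^k$ such that, for every $t\ge0$, substituting $u^j_t$ and $v^k_t$ into $W_i$ gives $u^i_{t+1}$ without cancellation. Suppose that for some $q$ the inputs are tame along each residue class modulo $q$. Then for some $p$ all sequences $(u^i_{pt})_t$ are tame.
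\end{lem}

\begin{proof}
For any $p$ the sequences $u^i_{pt}$ satisfy a recursion of the same kind, with inputs $(v^k_{pt+m})_t$ for $0\le m<p$. We make this change of step several times.

First, we may assume that the inputs are tame and that the matrix $M$, where $M_{ij}$ counts $u^j$ in $W_i$, is in primitive Frobenius form. If $n_{jk}$ counts $v^k$ in $W_j$, then
\begin{equation}\label{lengths}
|u^i_t|=\sum_j(M^t)_{ij}|u^j_0|+\sum_{j,k}n_{jk}\sum_{s<t}(M^{t-1-s})_{ij}|v^k_s| .
\end{equation}
By Lemma \ref{conv} this sequence is regular, so it is bounded or tends to infinity. The word $W_i$ of a bounded variable contains only bounded symbols. Hence for large $t$ the tuple of bounded variables evolves under a fixed map and takes finitely many values. After changing the step we may assume that it is eventually constant.

For an unbounded variable $u^i$, consider the first unbounded symbol of $W_i$. After another change of step, this symbol is either an input, or a variable $u^j$ that is itself the first unbounded symbol of $W_j$. For such $j$ there is a fixed path $c$ such that $u^j_{t+1}$ begins with $c\,u^j_t$ for all large $t$. Then $u^j_{t+s}$ begins with $c^su^j_t$, so the prefixes of $u^j$ stabilize, whether or not $c$ is trivial. It follows that the prefixes of all unbounded variables stabilize. The same argument applies to suffixes.

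Now fix $w$. The number $m^j_t$ of occurrences of $w$ in $u^j_{t+1}$ that do not lie inside a single factor of $W_j$ is eventually constant. The count $|u^i_t|_w$ is given by (\ref{lengths}), with $|\cdot|_w$ in place of $|\cdot|$, plus the terms $\sum_{s<t}(M^{t-1-s})_{ij}m^j_s$. By Lemma \ref{conv}, each summand is either subordinate to the corresponding summand of (\ref{lengths}), or is regular and bounded by $|u^i_t|$. Hence $|u^i_t|_w$ is subordinate to $|u^i_t|$.
\end{proof}

\section{Convergence for automorphisms}\label{auto}

The goal of this section and the next is the following result. Here and below, rank one is trivial and we assume $N\ge2$ in the proofs.

\begin{thm}\label{autthm}
Let $\phi$ be an automorphism of $F$. There are $q\ge1$ and a finite set $\Gamma$ of growth types such that, for every current $\mu\ne0$, the sequence $\phi^{qt}\mu$ has a type in $\Gamma$. If $\mu$ is fixed by a positive power of $\phi$, then $\mu$ lies in the closed convex cone spanned by the counting currents of the $\phi$-periodic conjugacy classes.
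\end{thm}

\subsection{Train tracks}\label{CT}
Let $f:G\to G$ be a homotopy equivalence. A decomposition of a path or line into subpaths is a \emph{splitting} if, for every $t$, their $f^t_\#$-images concatenate without cancellation. The subpaths need not end at vertices. A \emph{Nielsen path} is a path fixed by $f_\#$. A turn is \emph{illegal} if some iterate of $f$ identifies its two directions.

By Feighn and Handel \cite[Theorem 4.28, Lemma 4.42]{FH}, a positive power of $\phi$ is represented by a \emph{completely split train track map} (CT) $f:G\to G$, which we take to be linear on edges. It comes with invariant subgraphs $\emptyset=G_0\subset G_1\subset\dots\subset G_m=G$. The \emph{stratum} $H_r$ consists of the edges of $G_r$ that are not in $G_{r-1}$. Any given nested sequence of invariant free factor systems can be made to occur among the systems $[G_r]$ determined by these subgraphs. A path or line in $G_r$ but not in $G_{r-1}$ has \emph{height} $r$. A path in $G_r$ is \emph{$r$-legal} if it crosses no illegal turn in $H_r$. We use only the following properties.

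\begin{enumerate}
\item[(T1)] Each stratum $H_r$ is of one of three kinds. It may be a contractible component of $G_r$. It may be a single edge $E$ with $f(E)=Eu$, where $u\subset G_{r-1}$ is possibly trivial (``NEG''); then every line in $G_r$ splits at the initial vertices of all its edges $E$ and the terminal vertices of all its edges $\bar E$. Or its transition matrix is primitive with Perron-Frobenius eigenvalue $\lambda_r>1$ (``EG''). See \cite[Lemmas 4.15, 4.21]{FH} and \cite[Lemma 4.1.4]{BFH2}.

\item[(T2)] Let $H_r$ be EG. The image of an edge of $H_r$ begins and ends with edges of $H_r$. If $\alpha$ is $r$-legal, so is $f^t_\#\alpha$, and no part of $H_r$ is cancelled when $f^t(\alpha)$ is reduced. Moreover $\alpha$ splits at each vertex that bounds one of its segments in $H_r$. For paths in $G_r$, the map $f_\#$ does not increase the number of illegal turns in $H_r$. See \cite[\S5, Lemma 5.8]{BH}.

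\item[(T3)] There is a set of edge paths called \emph{terms}. The $f_\#$-image of a term splits into terms. For every edge path $\sigma$ and all large $k$, the path $f^k_\#\sigma$ splits into terms. All but finitely many terms lie in finitely many families $\{E\omega^k\bar E'\}_{k\in\Z}$, where $\omega$ is a closed Nielsen path, $f(E)=E\omega^d$ and $f(E')=E'\omega^{d'}$. If $H_r$ is EG, the terms of height $r$ are the edges of $H_r$ and at most one Nielsen path $\rho_r$, with both orientations. See \cite[Definition 4.7, Corollary 4.19, Lemma 4.25]{FH}.

\item[(T4)] Let $H_r$ be EG, and let $\sigma\subset G_r$ be a finite path whose endpoints need not be vertices. For large $k$, the path $f^k_\#\sigma$ splits into $r$-legal paths and periodic Nielsen paths with endpoints at vertices. This combines \cite[Lemmas 4.2.5, 4.2.6]{BFH2} with property (Vertices) of \cite[Definition 4.7]{FH}.
\end{enumerate}

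A current has \emph{height} $r$ if almost every line does. By recurrence, almost every line then crosses $H_r$ infinitely often in both directions. Every current is the sum of its parts of the various heights, and $f^{\pm1}$ preserves heights because it preserves each $[G_r]$. We write $|\mu|_r$ for the total weight of the oriented edges of $H_r$.

If there is a line of height $r$ then $[G_{r-1}]\ne[G_r]$, so $H_r$ is NEG or EG. At most $2N-1$ heights occur, because the sum $\sum(2\rk A_i-1)$ over the components $A_i$ of a free factor system strictly increases under proper inclusion.

\subsection{Loops}

\begin{lem}\label{loops}
There is $p_0\ge 1$ such that, for every multiple $p$ of $p_0$, the map $f^p$ fixes all periodic vertices, and there are a finite set $\Gamma_0$ of types and a constant $C$ with the following properties. Let $x$ be a periodic vertex, and let $\Phi_x$ be the automorphism of $\pi_1(G,x)$ induced by $f^p$.

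(a) For every non-trivial loop $\sigma$ at $x$, the sequence $|\Phi_x^t\sigma|$ has a type $\gamma_\sigma\in\Gamma_0$, and $|\Phi_x^t\sigma|_w/\gamma_\sigma(t)$ converges for all $w$. If $\gamma_\sigma$ is bounded, then $\Phi_x\sigma=\sigma$ and $\gamma_\sigma=1$.

(b) For $\gamma\in\Gamma_0$, the subgroup $K_\gamma=\{\sigma:|\Phi_x^t\sigma|=O(\gamma(t))\}$ is invariant under $\Phi_x^{\pm1}$, and $|\Phi_x^t\sigma|\le C\gamma(t)|\sigma|$ for all $\sigma\in K_\gamma$ and $t\ge1$.
\end{lem}

\begin{proof}
(a) The sequence $f^t_\#(E\omega^k\bar E')=E\omega^{k+t(d-d')}\bar E'$ is tame, of type $1$ or $t$. The iterates of the finitely many other terms satisfy a recursion as in Lemma \ref{rec}, with inputs of this form. So for suitable $p_0$ the sequence $f^{pt}_\#\tau$ is tame for every term $\tau$, and finitely many types occur.

By (T3), some $\Phi_x^k\sigma$ splits into terms. If one of them has unbounded type, then the boundedly many occurrences of $w$ at the junctions are negligible, and the claim follows. Otherwise $\Phi^t_x\sigma$ is eventually constant, and so $\Phi_x\sigma=\sigma$.

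(b) Invariance is clear. Consider the groupoid generated by the terms of type at most $\gamma$. It is finitely generated, because each family in (T3) lies in a set $E\langle\omega\rangle\bar E'$ and subgroups of $\langle\omega\rangle$ are cyclic. So its vertex group $L\le K_\gamma$ at $x$ is finitely generated. By (T3), each $\sigma\in K_\gamma$ satisfies $\Phi^k_x\sigma\in L$ for all large $k$. In particular $\Phi_x^kL\le L$ for large $k$.

An automorphism of a free group that maps a finitely generated subgroup into itself maps it onto itself \cite[Lemma 6.0.6]{BFH2}. Hence $\Phi_x^kL=L$ for large $k$, and $K_\gamma=L$. Finitely generated subgroups of free groups are undistorted. So every $\sigma\in K_\gamma$ is a product of $O(|\sigma|)$ elements of a fixed finite subset of $K_\gamma$, and the bound follows.
\end{proof}

\subsection{Currents that vanish in the past}
Let $\D_r$ be the cone of currents $\mu$ of height $r$ with $|f^{-t}\mu|_r\to0$. The next lemma adapts the usual proof that an attracting lamination is uniquely ergodic (compare \cite{Ma,Gup}).

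\begin{lem}\label{past}
If $H_r$ is not EG then $\D_r=\{0\}$. If $H_r$ is EG, then $\D_r$ is spanned by at most two ergodic currents, its geodesic currents form at most one ray, and $f^2\mu=\lambda_r^2\mu$ for all $\mu\in\D_r$.
\end{lem}

\begin{proof}
If $H_r$ is NEG, then $|\cdot|_r$ is $f$-invariant on currents of height $r$. So let $H_r$ be EG, let $\mu\in\D_r$, and put $\nu_t=f^{-t}\mu$. Let $I(\nu)$ be the total weight of the illegal turns in $H_r$. By (T2) we have $I(\nu_t)\le I(\nu_{t+s})\le|\nu_{t+s}|_r\to0$ as $s\to\infty$. So almost every line of $\nu_t$ is $r$-legal.

Let $\vec\nu_t$ be the vector of weights of the oriented edges of $H_r$, and let $M$ be the transition matrix on these oriented edges. Then $\vec\nu_t=M^s\vec\nu_{t+s}$, so $\vec\nu_t$ lies in $P=\bigcap_sM^s(\R_{\ge0}^n)$. The directed graph of $M$ doubly covers that of a primitive matrix. Hence $M^2$ is primitive or is the direct sum of two primitive matrices, each with Perron-Frobenius eigenvalue $\lambda_r^2$. Thus $P$ is spanned by at most two eigenvectors of $M^2$ with this eigenvalue, and $\vec\nu_{2t}=\lambda_r^{-2t}\vec\nu_0$.

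Let $w$ begin and end with edges of $H_r$. In the $f^{t}_\#$-image of an $r$-legal line, each occurrence of $w$ begins in a subpath $f^t_\#(e)$ with $e$ in $H_r$. At most $|w|$ occurrences begin in this subpath and leave it. Since $|\nu_t|_r\to0$, we obtain
\[
\mu(w)=\lim_{t\to\infty}\lambda_r^{-2t}\sum_{e\text{ in }H_r}\mu(e)\,|f^{2t}_\#(e)|_w .
\]
These weights determine a current of height $r$. So $\mu\mapsto\vec\nu_0$ is a linear injection of the span of $\D_r$ into the span of $P$. This gives $f^{-2}\mu=\lambda_r^{-2}\mu$. For geodesic $\mu$ the vector $\vec\nu_0$ is symmetric under reversal of edges, and the symmetric vectors of $P$ form one ray. Finally, $\D_r$ contains every current dominated by one of its elements, and it cannot contain three mutually singular non-zero currents. So it is spanned by at most two ergodic ones.
\end{proof}

\subsection{Split currents}

\begin{defn}\label{split}
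An ergodic current $\nu$ is \emph{split} at a periodic vertex $x$ if there is a stationary ergodic sequence $(\sigma_i)$ of non-trivial loops at $x$, with $\E|\sigma_1|<\infty$, such that:
\begin{enumerate}
\item almost surely, each product $g_n=\sigma_1\cdots\sigma_n$ is a splitting;
\item there is $c>0$ with $\frac1n|g_n|_w\to c\,\nu(w)$ for all $w$, almost surely and in mean.
\end{enumerate}
\end{defn}

If $\nu$ is split at $x$, then $f\nu$ is split at $f(x)$.

\begin{prop}\label{dichotomy}
Let $\mu$ be an ergodic current of height $r$. Then $f^k\mu$ is split at a periodic vertex for some $k\geq 0$, or $|f^t\mu|_r\to0$.
\end{prop}

We defer the proof to \S\ref{proofdich}, and first derive the theorem.

\begin{proof}[Proof of Theorem \ref{autthm}]
Let $f$ represent $\phi^a$. Choose a second CT $f':G'\to G'$ that represents $\phi^{-ab}$ for some $b\ge1$, and whose filtration realizes all the systems $[G_r]$. Let $p$ be a multiple of $p_0$ and of $2b$. Put $q=ap$ and $\psi=\phi^q$. We claim that there are a finite set $\Gamma$ and a constant $C$ such that, for every ergodic $\mu\neq0$,
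\begin{equation}\label{claim}
\psi^t\mu\text{ has a type }\gamma\in\Gamma,\quad\text{and}\quad\|\psi^t\mu\|\le C\gamma(t)\|\mu\|\text{ for all }t\ge1 .
\end{equation}
Let $r$ be the height of $\mu$, and apply Proposition \ref{dichotomy}.

\smallskip\noindent
{\bf Case 1:} $|f^t\mu|_r\to0$.

Let $[G'_{s_0}]=[G_{r-1}]$. On $G'$ the current $\mu$ has some height $s>s_0$. The change of marking $G\to G'$ can be chosen to map each component of $G_{r-1}$ into $G'_{s_0}$ or to a point. Then the weight of $H'_s$ in any current on $G_r$ is at most a constant times the weight of $H_r$. Hence $\mu$ lies in the cone $\D_s$ of $f'$. By Lemma \ref{past}, $\psi\mu=\theta\mu$, where $\theta<1$ belongs to a finite set. This gives (\ref{claim}).

\smallskip\noindent
{\bf Case 2:} $\nu=\psi^k\mu$ is split at $x$ for some $k$.

Write $\Phi=\Phi_x$, and let $\gamma$ be the largest value that $\gamma_{\sigma_1}$ takes with positive probability. Then $g_n\in K_\gamma$ almost surely. By Lemma \ref{cont}(a),
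\begin{equation}\label{means}
c\,(\psi^j\nu)(w)=\lim_{n\to\infty}\tfrac1n\E|\Phi^jg_n|_w\qquad\text{for all }j\in\Z .
\end{equation}
Apply Lemma \ref{loops}(b) to $\Phi^{-k}g_n\in K_\gamma$, and use (\ref{means}) with $j=-k$ and $j=t-k$. This gives the inequality in (\ref{claim}), with a constant that does not depend on $k$.

Suppose $\gamma=1$. Then $\Phi g_n=g_n$, so $\psi\nu=\nu$ and $\mu=\nu$. Almost surely $\sigma_{n+1}=\sigma_1$ for infinitely many $n$, and for these $n$ the loop $g_n$ is a circuit. So $\mu$ is a limit of multiples of counting currents of $\psi$-fixed conjugacy classes.

Suppose that $\gamma$ is unbounded. Since $g_n$ is a splitting, (\ref{means}) gives
\[
\big|\,c\,(\psi^t\nu)(w)-\E|\Phi^t\sigma_1|_w\,\big|\le|w|\qquad(t\ge0).
\]
The random variables $|\Phi^t\sigma_1|_w/\gamma(t)$ converge by Lemma \ref{loops}(a), and they are dominated by $C|\sigma_1|$. So $\psi^t\nu/\gamma(t)$ converges. The limit is non-zero, because $\gamma_{\sigma_1}=\gamma$ with positive probability. This proves (\ref{claim}).

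\smallskip
For an arbitrary current take the ergodic decomposition $\mu=\int\mu_y\,dy$. Let $\gamma$ be the largest type in $\Gamma$ that occurs for a set of $y$ of positive measure. By (\ref{claim}) and dominated convergence,
\[
\lim_{t\to\infty}\frac{\psi^t\mu}{\gamma(t)}=\int\lim_{t\to\infty}\frac{\psi^t\mu_y}{\gamma(t)}\,dy\ne0 .
\]
If $\mu$ is fixed by a power of $\phi$, then $\gamma=1$ and the left side is $\mu$. The right side is the integral of the components of type $1$, which were described in Case 2.
\end{proof}

\section{Proof of Proposition \ref{dichotomy}}\label{proofdich}

Assume $\|\mu\|=1$. We produce split currents as follows. Suppose that a measurable shift-equivariant rule marks a non-empty set of edges in almost every line $\ell$. Suppose that it assigns to each marked edge a visit of $f^k_\#\ell$ to a fixed choice of periodic vertex $x$, and that cutting at these visits is a splitting. Suppose finally that each visit lies in the image of the stretch of $\ell$ from its marked edge through the next one. Then, after discarding repeated cuts, the resulting loops are as in Definition \ref{split} for $f^k\mu$. Indeed, the first return map to a marked edge is ergodic, the loops have finite mean length by Kac's formula, and their concatenation is $f^k_\#\ell$.

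If $H_r$ is NEG, then (T1) provides such a rule with $k=0$. From now on $H_r$ is EG.

\smallskip

Lift $f$ and the line $\ell$ to the universal cover, keep the same names, and put $\ell_t=f^t_\#\ell$. These lines are oriented, and $\ell_t\subset f(\ell_{t-1})$. For $y\in\ell_t$ let $b_t(y)$ be the first point of $\ell_{t-1}$ that $f$ maps to $y$. It exists because $f$ is proper. The map $b_t$ is strictly increasing: in a tree, a path that comes from the negative end of $\ell_t$ passes the points of $\ell_t$ for the first time in their natural order. Define
\[
Z_t=b_1b_2\cdots b_t\big(\{\text{interior points of the $H_r$-edges of }\ell_t\}\big)\subset\ell .
\]
Since $f$ preserves the vertex set and $G_{r-1}$, we have $Z_0\supset Z_1\supset\cdots$. The map $f^t$ is strictly increasing on $Z_t$, with values in $\ell_t$.

Call an edge of $\ell$ \emph{persistent} if it meets every $Z_t$. This notion is measurable and independent of the lifts. By ergodicity there are two cases.

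\medskip\noindent
{\bf Case 1:} Almost every line has a positive density of persistent edges.

List them in order as $J_i$, $i\in\Z$, and let $y_i$ be the first point of the non-empty compact set $\bigcap_t\overline{Z_t\cap J_i}$. By continuity, $f^t$ is weakly increasing on $\overline{Z_t}$, with values in $\ell_t$. Therefore the possibly degenerate pieces $\alpha_i=[y_i,y_{i+1}]$ form a splitting of $\ell$.

Call a path in $G_r$ \emph{essential} if each of its $f^t_\#$-images contains a non-degenerate segment of $H_r$. The segment $[y_i,y_{i+3}]$ contains $J_{i+1}$ and $J_{i+2}$, so for every $t$ it contains two points of $Z_t$. Their $f^t$-images are distinct interior points of $H_r$-edges, and they lie on $f^t_\#[y_i,y_{i+3}]$. So this segment is essential. A path that is trivial or lies in $G_{r-1}$ stays so under $f_\#$. Hence one of $\alpha_i,\alpha_{i+1},\alpha_{i+2}$ is essential.

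We claim that some iterate of an essential piece $\alpha$ splits at a vertex, which may be one of its endpoints. Apply (T4). If a periodic Nielsen path appears, we are done. Otherwise one of the $r$-legal subpaths is essential. Its iterates cannot all lie in the interiors of edges of $H_r$, because $f$ is linear on edges and $H_r$ is EG. So one iterate has a segment in $H_r$ that ends at a vertex, and it splits there by (T2). This proves the claim. After further iteration the vertex projects to a periodic vertex of $G$.

There are countably many pairs $(k,x)$ with $x$ periodic. So for one of them, $f^k_\#\alpha_i$ splits at a lift of $x$ for a set of $i$ of positive density. For these $i$, mark $J_i$ and cut at the first such lift. We make at most one cut in each piece of a splitting, so the result is a splitting of $\ell_k$. Hence $f^k\mu$ is split at $x$.

\medskip\noindent
{\bf Case 2:} Almost no line has a persistent edge.

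We first show that, for such a line, the $r$-legal subpaths of all the $\ell_t$ contain at most $L$ edges of $H_r$, where $L$ depends only on $f$. This is the critical constant argument of \cite{BFH1}.

Give the edges of $H_r$ their Perron-Frobenius lengths, and all other edges length $0$. Then $\len(f_\#\alpha)=\lambda_r\len(\alpha)$ for $r$-legal edge paths $\alpha$. By bounded cancellation there is an integer $B$ such that the $f$-image of any geodesic lies within $B$ edges of its $f_\#$-image. Let $\alpha=[u,v]\subset\ell_t$ be an $r$-legal edge path, and let $\alpha'$ be obtained from $f_\#\alpha$ by deleting $B+1$ edges at each end. Then $\alpha'\subset\ell_{t+1}$, since $f(u)$ and $f(v)$ are within $B$ of $\ell_{t+1}$. No point of $\ell_t$ before $u$ maps to a point $y\in\alpha'$, since otherwise $f(u)$ would be within $B$ of $[y,f(v)]$. Hence $b_{t+1}(\alpha')\subset\alpha$.

Moreover $\len(\alpha')\ge\lambda_r\len(\alpha)-C'$ for a constant $C'$. If $\len(\alpha)>C'/(\lambda_r-1)$, then $\len(\alpha')>\len(\alpha)$, and the construction can be repeated forever. Then every $Z_{t+s}$ meets the bounded set $b_1\cdots b_t(\alpha)$. As the sets $Z_t$ are nested, some edge is persistent. This contradiction gives the bound $L$.

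Now consider an $H_r$-edge of $\ell_t$, with midpoint $y$. The point $b_1\cdots b_t(y)$ lies in an $H_r$-edge $J$ of $\ell$ that meets $Z_t$. By (T2), the given edge belongs to $f^t_\#J\cap\ell_t$, which is an $r$-legal subpath of $\ell_t$. So each $J$ accounts for at most $L$ edges. The ergodic theorem yields
\[
|f^t\mu|_r\le L\cdot\mu\{\ell:\text{the edge }e_0\text{ of }\ell\text{ meets }Z_t\}.
\]
The right side decreases to $L$ times the probability that $e_0$ is persistent, which is $0$. \qed

\section{Convergence for injective endomorphisms}\label{endo}

\subsection{Expanding immersions}\label{imm}
Let $\phi$ be injective but not surjective. We use the structure theorem of Mutanguha \cite[Overview and Part 1]{Mu} in the following form.

\begin{quote}
There is a minimal simplicial $F$-tree $S$, not a point, with trivial edge stabilizers and without vertices of valence two. There is a $\phi$-equivariant immersion $S\to S$ that sends vertices to vertices, and under whose iterates every edge becomes arbitrarily long. Finally, there is a possibly trivial free factor system $\mathcal A$ whose components fix vertices of $S$ and are permuted by $\phi$ up to conjugacy. Some power of $\phi$ maps every vertex stabilizer into a conjugate of a component of $\mathcal A$.
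\end{quote}

The graph $S/F$ has at most $3N-3$ edges, which we call \emph{top edges}. At each vertex $v$ attach a rose $R_v$ whose fundamental group is the vertex group $A_v$, and call the resulting graph $G$. The immersion lifts to a graph map $f:G\to G$ that represents $\phi$ and maps $R_v$ into $R_{f(v)}$. No top edge is ever cancelled when $f$ is applied to a path.

If $v$ is periodic, then the first return map of $f$ induces an automorphism of $A_v$. To see this, assume $A_v\neq 1$, and let $k$ be large and sufficiently divisible. A representative $\Theta$ of the outer class of $\phi^k$ maps $A_v$ into $A_v\cap A'$, where $A'$ is conjugate to a component of $\mathcal A$ and $\Theta(A')$ is conjugate to $A'$. Non-trivial elements fix at most one vertex of $S$, so $A'\le A_v$. Hence $\Theta(A')\le A'$, and $\Theta(A')=A'$ because free factors are malnormal. From $\Theta(A_v)\le\Theta(A')$ and injectivity we get $A_v=A'$. So $\Theta$ maps $A_v$ onto itself, and then so does the first return map.

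A \emph{passage} is a path $\tau=ege'$, where $e,e'$ are top edges and $g$ is a possibly trivial path in a rose. Let $U_t(e)$ be the part of $f^t_\#(e)$ from its first to its last top edge. Let $V_t(\tau)$ be the rose path between $U_t(e)$ and $U_t(e')$ in $f^t_\#\tau$. If a path has successive top edges $e_1,\dots,e_m$ and passages $\tau_1,\dots,\tau_{m-1}$, then its $f^t_\#$-image reads
\begin{equation}\label{tiles}
U_t(e_1)\,V_t(\tau_1)\,U_t(e_2)\cdots V_t(\tau_{m-1})\,U_t(e_m)
\end{equation}
from its first to its last top edge.

Every current is a sum $\mu'+\mu''$, where $\mu'$ is carried by the roses, and almost every line of $\mu''$ is a biinfinite chain of passages. The map $f$ respects this decomposition. We have $\sum_\tau\mu''(\tau)(|\tau|-1)=\|\mu''\|$, and (\ref{tiles}) gives
\begin{equation}\label{formula}
(f^t\mu'')(w)=\sum_{e\text{ top}}\mu''(e)|U_t(e)|_w+\sum_\tau\mu''(\tau)|V_t(\tau)|_w+O(|w|\,\|\mu''\|),
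\end{equation}
uniformly in $t$.

\subsection{Reduction to automorphisms}

\begin{prop}\label{injthm}
Let $\phi$ be injective. There are $q\ge1$ and a finite set of growth types such that, for every current $\mu\neq0$, the sequence $\phi^{qt}\mu$ has a type in this set.
\end{prop}

\begin{proof}
By Theorem \ref{autthm} we may assume that $\phi$ is not surjective. After passing to a power, the map on vertices and the map $e\mapsto(\text{first edge of }U_1(e))$ are idempotent. Then $f\mu'$ is carried by roses at fixed vertices, where Theorem \ref{autthm} applies. It remains to treat $\mu''\ne0$.

Fix a pair of top edges $(e,e')$ and consider the passages $\tau=ege'$. By idempotence there are a fixed vertex $v$ and elements $a,b\in A_v$, depending only on the pair, such that
\[
V_{t+1}(\tau)=a\,f_*(V_t(\tau))\,b\qquad(t\ge1).
\]
We make this affine recursion into an automorphism by adding two generators. Define $\Psi$ on $A_v*\langle s,s'\rangle$ by $\Psi|_{A_v}=f_*$, $\Psi(s)=sa$ and $\Psi(s')=bs'$. Then $\Psi^{t-1}(sV_1(\tau)s')=sV_t(\tau)s'$, and these words are cyclically reduced. Let $q$ be a common exponent from Theorem \ref{autthm} for the finitely many $\Psi$. By continuity of $\Psi$, the conclusion of that theorem holds along every residue class modulo $q$.

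First take a single passage $\tau$. By \cite{LL}, every element of a free group converges in the end compactification under a suitable power of a given automorphism. Enlarge $q$ accordingly, and apply this to $sV_1(\tau)s'$, to its $\Psi$-iterates, and to their inverses. Together with Theorem \ref{autthm} for the counting current of $sV_1(\tau)s'$, this shows that $V_t(\tau)$ is tame along each residue class modulo $q$. By (\ref{tiles}), applied to the paths $U_1(e)$, the sequences $U_t(e)$ satisfy a recursion as in Lemma \ref{rec}, with finitely many $V_t(\tau)$ as inputs. After enlarging $q$ again, all sequences $U_{qt}(e)$ are tame. Their types are unbounded, since the immersion is expanding.

Next, for each pair $(e,e')$ form
\[
\xi=\sum_{\tau=ege'}\mu''(\tau)\,\eta_{sV_1(\tau)s'} .
\]
This is a current of finite mass, because $|V_1(\tau)|=O(|\tau|)$. For paths $w$ in $R_v$ we have $(\Psi^{t-1}\xi)(w)=\sum_{\tau=ege'}\mu''(\tau)|V_t(\tau)|_w$, while the weights of $s$ and $s'$ do not depend on $t$. By Theorem \ref{autthm}, the contribution of the pair to (\ref{formula}) is, along multiples of $q$, either bounded or of an unbounded type from a finite set.

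Now divide (\ref{formula}) by the largest type that occurs in either sum. This type is unbounded, since the first sum is non-empty. So the bounded terms disappear, and $f^{qt}\mu''$ has this type.
\end{proof}

\section{Eigencurrents and periods}\label{periods}

Let $\phi$ be injective. A current $\nu\neq 0$ is \emph{periodic with factor} $\lambda>0$ if $\phi^m\nu=\lambda^m\nu$ for some $m\ge1$. An integer $p\ge1$ is a \emph{period} of $\phi$ if $\phi^p\nu=\lambda^p\nu$ for all periodic currents $\nu$.

We say that an integer has \emph{size} $n$ if it is the order of a permutation of $n$ letters. Sizes add under least common multiples. If $p$ has size $n\geq 1$, then $jp$ has size $jn$.

\subsection{Periods of automorphisms}

\begin{prop}\label{autper}
Every automorphism $\phi$ has a period of size $32N$. If $\phi$ acts trivially on $H_1(F;\Z/3)$, then $2$ is a period, and $\phi\nu=\lambda\nu$ for every periodic geodesic current $\nu$ with factor $\lambda$.
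\end{prop}

\begin{proof}
We keep $f$, $\psi=\phi^q$ and $\Phi_x$ from the proof of Theorem \ref{autthm}.

\smallskip\noindent
{\bf Factors $\lambda\ne1$.} If $\nu$ is periodic with factor $\lambda>1$, then $\phi^{-t}\nu\to0$. So its part of height $r$ lies in $\D_r$. By Lemma \ref{past}, $\nu$ is a finite sum of ergodic periodic currents, necessarily with factor $\lambda$, and there are at most $2(2N-1)$ rays of ergodic periodic currents with factor greater than $1$. The same argument for $\phi^{-1}$ handles $\lambda<1$. So $\phi$ permutes at most $8N$ rays. The order of this permutation is a period for all factors $\lambda\neq1$.

\smallskip\noindent
{\bf The factor $\lambda=1$.} By Theorem \ref{autthm} and continuity, it suffices to find an integer $p$ of size $24N$ such that $\phi^p$ fixes all periodic conjugacy classes.

We first show that, for each $r$, there is a periodic vertex $x_r$ such that every periodic circuit $c$ of height $r$ is conjugate into $\Fix\Phi_{x_r}$. If $H_r=\{E\}$ is NEG, take the initial vertex of $E$. By (T1), $c$ can be based there so that all its iterates are cyclically reduced. They then have bounded length, and Lemma \ref{loops}(a) applies.

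If $H_r$ is EG, then $\eta_c$ falls under Case 2 of the proof of Theorem \ref{autthm}, with $\gamma=1$. So a power of the root of $c$ is represented by a loop fixed by some $\Phi_x$. By (T3) this loop splits into terms of bounded type, and one of them is $\rho_r$ or its reverse. Permuting the terms cyclically gives a loop of bounded type at the initial vertex $x_r$ of $\rho_r$. This loop is fixed by $\Phi_{x_r}$, and fixed subgroups are closed under taking roots.

Let $\mathcal S$ be the set of conjugacy classes of the following subgroups:
\begin{enumerate}
\item the non-cyclic subgroups $\Fix\Psi$, where $\Psi$ represents the outer class of $\psi$;
\item the maximal cyclic subgroups generated by an element of a periodic class and not conjugate into a subgroup of kind (1).
\end{enumerate}
The set $\mathcal S$ is $\phi$-invariant and carries all periodic classes. The subgroups of kind (1) satisfy $\sum(\rk K-1)\le N-1$ \cite[Corollary 6.4]{BH}, so their ranks add up to at most $2N-2$. Each subgroup of kind (2) is conjugate to some $\Fix\Phi_{x_r}$, so there are at most $2N-1$ classes of them. The total rank of $\mathcal S$ is thus at most $4N$.

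Let $[K]\in\mathcal S$ have an orbit of length $j$, and let $\Theta$ represent the outer class of $\phi^j$, with $\Theta K=K$. Then $\Theta|_K$ has finite order in $\operatorname{Out}(K)$. This is clear if $K$ is cyclic. If $K=\Fix\Psi$, then $\Theta^q$ and $\Psi^j$ differ by conjugation by an element of the normalizer of $K$, in which $K$ has finite index.

By Culler's realization theorem \cite{Cu}, the outer class of $\Theta|_K$ is induced by an automorphism of a graph with at most $6\rk K$ oriented edges. So all conjugacy classes carried by the orbit of $[K]$ are fixed by $\phi^{p_K}$, for some $p_K$ of size $6j\rk K$. Taking the least common multiple over the orbits gives size $24N$.

\smallskip\noindent
{\bf Trivial action modulo $3$.} By Handel and Mosher \cite[Part II, Theorems 3.1 and 4.1]{HM}, such a $\phi$ fixes every periodic conjugacy class of elements and of free factors. The first fact settles $\lambda=1$. By the second, $\phi$ preserves each $[G_r]$, and hence each $\D_r$. So it permutes the at most two ergodic rays of $\D_r$, and it preserves its geodesic ray. This settles $\lambda>1$, and $\lambda<1$ is symmetric.
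\end{proof}

\subsection{Periods of injective endomorphisms}

\begin{prop}\label{injper}
Every injective endomorphism has a period of size $38N$.
\end{prop}

\begin{proof}
We may assume that $\phi$ is not surjective, and use \S\ref{imm}. If $\phi^m\nu=\lambda^m\nu$, the same equation holds for the parts $\nu'$ and $\nu''$.

The current $\nu'$ is carried by the roses at periodic vertices. Consider a cycle of $j$ vertices whose groups have rank $n\geq1$. The first return maps on these groups are mutually conjugate automorphisms. By Proposition \ref{autper}, an integer of size $32jn$ is a period for the currents on this cycle of roses. Since $\sum jn\le N$, an integer of size $32N$ works for all $\nu'$.

Suppose $\nu''\ne0$. Let $M$ be the transition matrix of $f$ on the at most $6N$ oriented top edges, and let $\vec\nu$ be the vector of their weights. Then $M^m\vec\nu=\lambda^m\vec\nu$, and $\lambda>1$ because the immersion is expanding. The least common multiple $p'$ of the periods of the irreducible blocks of $M$ has size $6N$. The coordinates of $\lambda^{-p't}M^{p't}\vec\nu$ are periodic in $t$, and they are regular by Lemma \ref{conv}(b). So they are constant, and $M^{p'}\vec\nu=\lambda^{p'}\vec\nu$.

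If $w$ begins and ends with top edges, then (\ref{formula}) gives
\[
\nu''(w)=\lim_{t\to\infty}\lambda^{-mt}\sum_e\nu''(e)\,|U_{mt}(e)|_w .
\]
These weights determine $\nu''$. The same formula applies to $\lambda^{-p'}f^{p'}\nu''$, which has the same vector $\vec\nu$. Hence $f^{p'}\nu''=\lambda^{p'}\nu''$.
\end{proof}

We can now prove the theorems stated in the Introduction.

\begin{proof}[Proof of Theorems \ref{main} and \ref{IA}]
First let $\phi$ be injective and $\mu\neq 0$. Let $p$ be a period of $\phi$, and take $q$ in Proposition \ref{injthm} to be a multiple of $p$. For some pair $(\lambda,d)$ in a finite set we have
\[
\frac{\phi^{qt}\mu}{(qt)^d\lambda^{qt}}\longrightarrow\nu\ne0 .
\]
Continuity gives $\phi^q\nu=\lambda^q\nu$, and therefore $\phi^p\nu=\lambda^p\nu$. Using continuity again, for each $j\geq 0$,
\[
\frac{\phi^{qt+pj}\mu}{(qt+pj)^d\lambda^{qt+pj}}\longrightarrow\lambda^{-pj}\phi^{pj}\nu=\nu .
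\]
So we have convergence along all multiples of $p$, with $\mu_\infty=p^d\nu$. With Proposition \ref{injper}, this proves Theorem \ref{main} for injective $\phi$. With Proposition \ref{autper} it proves Theorem \ref{IA}, since a limit of geodesic currents is geodesic.

Now let $\phi$ be arbitrary. Free groups of finite rank are Hopfian, so the rank of $\phi^k(F)$ drops at each step until $\phi$ becomes injective on it. Hence $\phi$ restricts to an injective endomorphism of $K=\phi^N(F)$, which has rank at most $N$. Let $\iota:G_K\to R$ be the immersion of the Stallings graph of $K$ into the rose. Let $\pi:R\to G_K$ represent $\phi^N$, and let $h:G_K\to G_K$ represent $\phi|_K$. By Lemma \ref{cont},
\[
\phi^t\mu=\iota\big(h^{t-N}(\pi\mu)\big)\qquad(t\ge N).
\]
If $\pi\mu=0$, we have the first alternative of Theorem \ref{main}. Otherwise apply the injective case to $h$, with its period $p$, and to the current $h^{pN-N}(\pi\mu)$. We obtain a limit $\nu\neq0$ with $h^p\nu=\lambda^p\nu$. The map $\iota$ is continuous and preserves mass, so the limit $\mu_\infty$ exists and is a positive multiple of $\iota\nu\neq0$. Finally, the last assertion of Lemma \ref{cont} gives
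\[
\phi^p(\iota\nu)=(\phi^p\circ\iota)\nu=(\iota\circ h^p)\nu=\lambda^p\,\iota\nu .\qedhere
\]
\end{proof}

\end{document}
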